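# The Go-or-Grow particle system: optimal and uniform-in-time hydrodynamics, and the sharp front speed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demircigil and Tomasevic proved a qualitative finite-time hydrodynamic limit for Brownian particles in which the $K$ leaders branch and the others have drift $\chi$. We prove this limit for arbitrary initial measures, with the optimal rate $K^{-1/2}$. For $\chi>1$ we prove that it holds uniformly in time, up to translation, with a polynomial rate. We then prove their conjecture that the system has a speed $\sigma_K$ converging to the minimal wave speed $\sigma^*$. We also find the exact leading behaviour of $\sigma^*-\sigma_K$ for every $\chi>0$. There are five regimes, with transitions at $\chi=1$ and $\chi=\sqrt2$.

## 1. Introduction

Fix an integer $K\ge1$ and $\chi>0$. Finitely many particles diffuse on $\mathbb R$ with generator $\partial_x^2$. The $K$ rightmost branch at rate 1, and all the others have drift $\chi$. Write $X_1(t)\ge\dots\ge X_{n_t}(t)$ for their positions, and set
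$$\mu^K_t=\frac1K\sum_i\delta_{X_i(t)},\qquad F^K_t(x)=\mu^K_t((x,\infty)).$$
The initial configuration is nonempty, and deterministic unless we say otherwise. The limit equation is
$$\partial_tF=\partial_x^2F-\chi\,\partial_xA(F)+B(F),\qquad A(z)=(z-1)_+,\quad B(z)=z\wedge1. \tag{1}$$
Its minimal wave speed is $\sigma^*=2$ for $\chi\le1$ and $\sigma^*=\chi+1/\chi$ for $\chi>1$ [2, 3].

### Previous results

For this system the best results I know are those of Demircigil and Tomasevic [1].

- Their Theorem 2.4 shows that, on bounded time intervals and for finite limiting mass, subsequential limits of $F^K$ solve (1). It gives no rate.
- Their Theorem 2.6 gives uniqueness when the initial measure has a bounded integrable density that is bounded below near a point where $F_0=1$.
- Their Conjecture 2.7 asserts that (i) a speed $\sigma_K$ exists, (ii) the system seen from the front has a limit law, and (iii) $\sigma_K\to\sigma^*$.

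More is known for related models.

*Pulled fronts.* Brunet and Derrida [4] predicted a speed correction of order $\log^{-2}K$. It was proved by Bérard and Gouéré [5] for branching random walks with selection, and by Mueller, Mytnik and Quastel [6] for the noisy KPP equation. Mercer [7] recently obtained it, with error $o(\log^{-2}K)$, for a class of rank-based killing rules. The next term was predicted in [8]. It appears rigorously on the time scale $\log^3K$, for prepared initial data, in [9, 10].

*Pushed fronts.* Birzu, Hallatschek and Korolev [11] predicted a division into fully pushed and semi-pushed fronts. Tourniaire [12] studied a semi-pushed model without interaction. Etheridge, Forien, Hughes and Penington [13] proved the fully pushed prediction for reaction–diffusion equations with Wright–Fisher noise of variance $1/N$. Their result holds for times of order $N$ and initial data near the wave, and they record the semi-pushed case as open.

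### New results

**Theorem 1 (optimal rate).** Let $a>0$ and $\varpi(x)=e^{-a|x|}$. Let $\|\cdot\|$ be the norm of $L^1(\varpi)=L^1(\mathbb R,\varpi\,dx)$, and let $F_0\in L^1(\varpi)$ and $T>0$.

(a) Equation (1) has a unique weak solution $F\in C([0,\infty);L^1(\varpi))$ starting from $F_0$.

(b) There is $C=C(\chi,a,T)$ such that, for every $K$ and every initial configuration,
$$\mathbb E\sup_{t\le T}\|F^K_t-F_t\|^2\le C\Big(\|F^K_0-F_0\|^2+\frac{\|F_0^K\|}{K}\Big).$$

(c) If $\|F_0^K-F_0\|\to0$ and $F_0$ is not constant, then $\liminf_K\sqrt K\,\mathbb E\sup_{t\le T}\|F^K_t-F_t\|>0$.

(d) Suppose $\mu_0^K$ is random and converges weakly in probability to a finite measure $\mu_0$, and let $F_0(x)=\mu_0((x,\infty))$. Then $\mu^K_t\to-\partial_xF_t$ weakly, uniformly on $[0,T]$, in probability.

This contains Theorems 2.4 and 2.6 of [1] without their moment and density assumptions. It also covers infinite limiting mass, including the travelling waves.

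For $\chi>1$ put
$$\lambda=\frac1\chi,\qquad \alpha=\chi^2,\qquad c_*=\frac{\alpha^2}{\alpha-1},\qquad \|f\|_\theta=\int|f(x)|\,\theta e^{\theta x}dx .$$
The minimal wave is $F^*(x)=e^{-\chi x}$ for $x\ge0$ and $F^*(x)=1-\chi x$ for $x\le0$. It satisfies $\|F^*\|_\lambda=c_*$. A *profile* is a nonnegative nonincreasing $F$ with $0<\|F\|_\lambda<\infty$. We write $\hat F$ for its unique translate with $\|\hat F\|_\lambda=c_*$.

**Theorem 2 (uniformity in time).** Let $\chi>1$, $1<p<\min(2,\chi^2)$ and $\gamma=1-1/p$. Put $D(F)=\|\hat F\|_{\lambda/2}+\|\hat F\|_{p\lambda}$. There is $C=C(\chi,p)$ such that, for all $K\ge2$, all initial configurations and all profiles $F_0$,
$$\sup_{t\ge0}\mathbb E\|\hat F^K_t-\hat F_t\|_\lambda\le\|\hat F_0^K-\hat F_0\|_\lambda+CK^{-\gamma}\big(\log K+D(F_0^K)\big),$$
$$\limsup_{t\to\infty}\mathbb E\|\hat F^K_t-F^*\|_\lambda\le CK^{-\gamma}\log K .$$

**Theorem 3 (the speed).** For every $K$ and $\chi$ there is a constant $\sigma_K$ such that $X_i(t)/t\to\sigma_K$ almost surely, for every fixed $i$ and every initial configuration. As $K\to\infty$,
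$$\sigma^*-\sigma_K=\begin{cases}
\dfrac{\pi^2}{\log^2K}-\dfrac{6\pi^2\log\log K}{\log^3K}+O\Big(\dfrac{\log\log\log K}{\log^3K}\Big),&0<\chi<1,\\[3mm]
\dfrac{\pi^2}{4\log^2K}+O\Big(\dfrac{\log\log K}{\log^3K}\Big),&\chi=1,\\[3mm]
(1+o(1))\,\Gamma(\alpha+1)\,b_\chi\,c_*^{-\alpha}\,K^{1-\chi^2},&1<\chi<\sqrt2,\\[2mm]
(1+o(1))\,\dfrac{\sqrt2}{8}\,\dfrac{\log K}{K},&\chi=\sqrt2,\\[3mm]
(1+o(1))\,\dfrac{(\chi^2-1)^2}{\chi^5(\chi^2-2)}\,\dfrac1K,&\chi>\sqrt2 .
\end{cases}$$
Here $b_\chi\in(0,\infty)$ is a tail coefficient of the Fisher–KPP wave of speed $\sigma^*$, defined in Section 6.

Theorem 3 proves parts (i) and (iii) of the conjecture. To my knowledge its third line is the first rigorous semi-pushed speed asymptotics for interacting Brownian particles. We do not prove part (ii) for fixed $K$, nor uniformity in time for $\chi\le1$.

The main new tools are the exact speed formula of Section 5 and the Lyapunov functions of Lemma 7. Throughout, $c$ and $C$ denote positive constants independent of $K$ and of the configuration.

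## 2. Comparison and existence of the speed

Between births, the ranked particles form a normally reflected Brownian motion in the cone $x_1\ge\dots\ge x_n$ (see [14]):
$$dX_i=\sqrt2\,dW_i+\chi1_{i>K}\,dt+d\ell_i-d\ell_{i-1}.$$
The $W_i$ are independent Brownian motions. Each $\ell_i$ is nondecreasing and increases only when $X_i=X_{i+1}$, and $\ell_0=\ell_n=0$. This reflection problem has a unique solution for each driving path [15]. For $i\le K$, the particle of rank $i$, if present, is duplicated at the jumps of an independent rate-one Poisson process $N_i$.

Let $\Delta_iG$ be the change in $G$ when particle $i$ is duplicated. On symmetric functions the generator is
$$\mathcal LG=\sum_i\partial_i^2G+\chi\sum_{i>K}\partial_iG+\sum_{i\le K}\Delta_iG .$$

Write $y\preceq x$ if $y$ has no more particles than $x$ and $y_i\le x_i$ for each rank $i$ of $y$. Comparisons of the following kind are standard [10, 16].

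**Lemma 4.** Let $Y$ be a ranked system driven by the same noise as $X$, with $Y(0)\preceq X(0)$. If $Y$ is another Go-or-Grow system, then $Y\preceq X$ at all times. If $Y$ is a driftless branching Brownian motion from which particles may be deleted, then $Y\preceq X$ until $Y$ first has more than $K$ particles.

*Proof.* Let $Y$ have $m$ particles. Put $\delta_i=(Y_i-X_i)_+$ for $i\le m$, and $\delta_{m+1}=0$. Between jumps,
$$\tfrac12\,d\sum_i\delta_i^2\le\sum_{i<m}(\delta_i-\delta_{i+1})\,d\ell^Y_i-\sum_{i\le m}(\delta_i-\delta_{i+1})\,d\ell_i^X\le0 .$$
Indeed, $Y_i=Y_{i+1}$ implies $\delta_i\le\delta_{i+1}$, and $X_i=X_{i+1}$ implies $\delta_i\ge\delta_{i+1}$. The order is also preserved by duplicating the same rank in both systems, by adding a particle to $X$, and by deleting one from $Y$. ∎

Since $\mathcal L\sum e^{-x_i}\le2\sum e^{-x_i}$, the process $e^{-2t}\sum e^{-X_i(t)}$ is a supermartingale. So, starting from one particle at $0$,
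$$\mathbb P\big(X_i(s)\le-3t\text{ for some $i$ and some }s\le t\big)\le e^{-t}. \tag{2}$$

Let $m_{s,t}$ be the top position at time $t$ of the system started at time $s$ from one particle at $0$.

**Lemma 5.** The speed $\sigma_K$ of Theorem 3 exists. Moreover $\mathbb Em_{0,n}/n\to\sigma_K$, and $\sigma_K\ge\mathbb Em_{0,n}/n$ for every integer $n\ge1$.

*Proof.* Lemma 4 gives $m_{r,t}\ge m_{r,s}+m_{s,t}$. Also $m_{s,t}\ge\sqrt2(W_1(t)-W_1(s))$ and $\mathbb Em_{0,t}\le\log\mathbb E\sum e^{X_i(t)}\le Ct$. Kingman's theorem gives
$$m_{0,n}/n\to\sigma_K:=\sup_n\mathbb Em_{0,n}/n$$
almost surely and in $L^1$. The inequalities $m_{0,n}+m_{n,t}\le m_{0,t}\le m_{0,n+1}-m_{t,n+1}$ extend the almost sure limit to real times.

Any initial configuration $x$ dominates a single particle, so $\liminf X_1(t)/t\ge\sigma_K$. Conversely, run the one-particle system until it has as many particles as $x$. It then dominates a translate of $x$. The strong Markov property and Lemma 4 give $\limsup X_1(t)/t\le\sigma_K$.

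For rank $i$, compare with the system restarted from the leader alone at time $j=\lfloor t-\sqrt t\rfloor$. Outside an event whose probability is summable in $j$, that system has at least $i$ particles throughout $[j+\sqrt j,j+2\sqrt j]$, all above $X_1(j)-6\sqrt j$. This follows from the Poisson tail of $N_1$ and from (2). Borel–Cantelli finishes the proof. ∎

## 3. Proof of Theorem 1

In Steps 1 and 2, $\varpi$ may be either $e^{-a|x|}$ or $e^{ax}$. Let $P_t=e^{t\partial_x^2}$, with kernel $k_t$. Both weights satisfy $P_t\varpi\le e^{a^2t}\varpi$ and $\varpi(x+y)\le e^{a|y|}\varpi(x)$. Hence $P_t$ has norm at most $e^{a^2t}$ on $L^1(\varpi)$ and on $H=L^2(\varpi)$. Also $\|\partial_xP_tf\|\le Ct^{-1/2}\|f\|$ for $t\le T$.

**Step 1: the equation.** Define
$$\mathcal D_t(F)=\int_0^t\big[-\chi\,\partial_xP_{t-s}A(F_s)+P_{t-s}B(F_s)\big]ds .$$
For $\varphi\in C_c^\infty$, the function $P_{t-s}\varphi$ and its derivatives have Gaussian decay. Testing against it shows that weak solutions are exactly the solutions of $F_t=P_tF_0+\mathcal D_t(F)$. Since $A$ and $B$ are 1-Lipschitz,
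$$\|\mathcal D_t(F)-\mathcal D_t(G)\|\le C\int_0^t(t-s)^{-1/2}\|F_s-G_s\|\,ds. \tag{3}$$
Picard iteration proves (a).

**Step 2: the noise.** As in [1, 17], the numbers of drifting and of branching particles to the right of $x$ are exactly $KA(F^K(x))$ and $KB(F^K(x))$. Apply Itô's formula to $s\mapsto K^{-1}\sum_i\int_{-\infty}^{X_i(s)}P_{t-s}\varphi$. This gives
$$F^K_t=P_tF_0^K+\mathcal D_t(F^K)+M_t,\qquad M=M^W+M^N, \tag{4}$$
where
$$M^W_t=\frac{\sqrt2}K\int_0^t\sum_{i\le n_s}k_{t-s}(\cdot-X_i(s))\,dW_i(s),$$
$$M^N_t=\frac1K\int_0^t\sum_{i\le K\wedge n_{s-}}P_{t-s}1_{(-\infty,X_i(s-))}\,(dN_i(s)-ds).$$

Let $\Omega(y)=\int_{-\infty}^y\varpi$ and $R_t=\|F_t^K\|=K^{-1}\sum_i\Omega(X_i(t))$. We have $\Omega'\le a\Omega$ and $|\Omega''|\le a^2\Omega$. Thus $\mathcal LR^3\le CR^3$, and $\mathbb ER_t^3\le CR_0^3$ for $t\le T$. Moreover
$$\|k_s(\cdot-y)\|_H^2\le Cs^{-1/2}\Omega(y),\qquad\|1_{(-\infty,y)}\|^2_H=\Omega(y).$$

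Kotelenez's inequality [18] states the following. If $J$ is a square-integrable Hilbert-valued martingale with $J_0=0$, and $P_t$ is a $C_0$-semigroup with $\|P_t\|\le e^{ct}$, then $\int_0^tP_{t-s}dJ_s$ has a càdlàg version and
$$\mathbb E\sup_{t\le T}\Big\|\int_0^tP_{t-s}\,dJ_s\Big\|_H^2\le C\,\mathbb E\|J_T\|_H^2 .$$
Hence $\mathbb E\sup_{t\le T}\|M^N_t\|_H^2\le CR_0/K$.

For $M^W$ we use the factorization formula [19, §5.3]:
$$M^W_t=\frac{\sin(\pi/5)}\pi\int_0^t(t-s)^{-4/5}P_{t-s}V_s\,ds,$$
$$V_s=\frac{\sqrt2}K\int_0^s(s-r)^{-1/5}\sum_ik_{s-r}(\cdot-X_i(r))\,dW_i(r).$$
The Burkholder–Davis–Gundy (BDG) and Minkowski inequalities give
$$\mathbb E\|V_s\|_H^6\le C\,\mathbb E\Big(\frac1K\int_0^s(s-r)^{-9/10}R_r\,dr\Big)^3\le C(R_0/K)^3 .$$
Since $\frac45\cdot\frac65<1$, Hölder's inequality bounds $\sup_{t\le T}\|M_t^W\|_H^6$ by $C\int_0^T\|V_s\|_H^6ds$. Altogether,
$$\mathbb E\sup_{t\le T}\|M_t\|_H^2\le C\|F_0^K\|/K. \tag{5}$$

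**Step 3: conclusion.** For $\varpi=e^{-a|x|}$ we have $\|\cdot\|\le C\|\cdot\|_H$. By (3), (4) and Gronwall's lemma with a singular kernel,
$$\sup_{t\le T}\|F_t^K-F_t\|\le C\Big(\|F_0^K-F_0\|+\sup_{t\le T}\|M_t\|_H\Big).$$
With (5), this proves (b).

For (c), choose $\varphi\in C_c^\infty$ with $\int(\varphi^2)'F_0>0$, and let $\mathcal M$ be the martingale part of $\int\varphi F^K_t$. Subtracting the weak form of (1) gives $\sup_{t\le T}|\mathcal M_t|\le C\sup_{t\le T}\|F^K_t-F_t\|$. By (b), the continuous part $\mathcal M^c$ satisfies
$$K\langle\mathcal M^c\rangle_T=2\int_0^T\!\!\int(\varphi^2)'F_s^K\,dx\,ds\longrightarrow2\int_0^T\!\!\int(\varphi^2)'F_s\,dx\,ds>0$$
in probability. The lower BDG inequality and Fatou's lemma give (c).

For (d), pass to subsequences and condition on $\mu_0^K$, so that the initial data are deterministic. Then $\|F_0^K-F_0\|\to0$. The total mass $n_t/K$ has drift $B(n_t/K)$ and a martingale part of variance $O(1/K)$. It therefore converges uniformly to the solution of $m'=B(m)$, $m(0)=\mu_0(\mathbb R)$.

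By (b), $F_t$ is nonincreasing and $0\le F_t\le m(t)$. Letting $x\to\pm\infty$ in $F_t=P_tF_0+\mathcal D_t(F)$ gives $F_t(+\infty)=0$ and $F_t(-\infty)=m(t)$. No mass escapes, so the convergence in (b) implies weak convergence, uniformly on $[0,T]$. ∎

## 4. Proof of Theorem 2

Let $\mathsf T_tF_0=F_t(\cdot+\sigma^*t)$. Every profile is a limit of empirical tail functions. By Theorem 1(b), $\mathsf T_tF_0$ is therefore nonnegative and nonincreasing when $F_0$ is a profile.

**Lemma 6.** The flow $\mathsf T_t$ is nonexpansive for $\|\cdot\|_\lambda$ and preserves the norm of profiles. There is $\kappa>0$ such that, for every profile $F$,
$$\|\mathsf T_t\hat F-F^*\|_\lambda\le Ce^{-\kappa t}D(F).$$

*Proof.* In the moving frame, (1) reads
$$\partial_tG=G''+\sigma^*G'+G-(1+\chi\partial_x)A(G).$$
For two solutions put $\rho=\lambda e^{\lambda x}(G_1-G_2)$. Since $\lambda^2-\sigma^*\lambda+1=0$ and $\chi\lambda=1$,
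$$\partial_t\rho=\rho''+(b\rho)',\qquad b=\chi-\lambda-\chi\vartheta,\qquad\vartheta=\frac{A(G_1)-A(G_2)}{G_1-G_2}\in[0,1].$$
Where $G_1=G_2$ we set $\vartheta=1_{x<0}$. This linear equation has a unique $L^1$ solution, by the argument of Step 1. So $\rho_t$ is the image of $\rho_0$ under the transition kernel of $dY=-b(t,Y)dt+\sqrt2\,dW$. This proves nonexpansiveness. Taking $G_2=0$ proves that the norm of a profile is preserved.

Now take $G_1=\mathsf T_t\hat F$ and $G_2=F^*$, so that $\int\rho=0$. Monotonicity gives $G_1,G_2\le c_*e^{-\lambda x}$. Hence $b=\chi-\lambda>0$ for $x\ge\chi\log c_*$. For $x<0$ we have $\vartheta\ge1-1/F^*(x)$, whatever the value of $G_1\ge0$. Hence $b\le-\lambda/2$ to the left of a point depending only on $\chi$.

It follows that, for a small $\varepsilon\le\min(\lambda/2,(p-1)\lambda)$, the function $V=\cosh(\varepsilon x)$ satisfies $V''-bV'\le-cV+C$. By Aronson's Gaussian lower bound [20], the unit-time kernels started in any bounded set dominate a multiple of Lebesgue measure on $[0,1]$. The multiple depends only on the set and on $\sup|b|$.

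We use Harris' theorem in the form of [21]. A kernel with such a Lyapunov bound and minorization strictly contracts the norm $\int(1+\beta V)|\rho|$ on signed measures of mass zero. Both $\beta>0$ and the contraction factor depend only on the constants in those two conditions. Apply this on each unit time interval, and note that $\int(1+V)|\rho_0|\le CD(F)$. ∎

For a configuration $x$, set
$$Z_q=\sum_ie^{q\lambda x_i},\qquad w_i=\frac{e^{\lambda x_i}}{Z_1},\qquad S_q=\sum_iw_i^q .$$
Then $\|F^K\|_{q\lambda}=Z_q/K$ and $\|\hat F^K\|_{q\lambda}=c_*^qK^{q-1}S_q$. Also $w_i\le1/K$ for $i>K$. Write $D_0=D(F^K_0)$.

**Lemma 7.** There is $\eta\in(0,1)$ such that, for all large $K$ and all $t\ge0$,
$$\mathbb ES_p(t)\le CK^{1-p}(1+D_0e^{-ct}),\qquad \mathbb E\big[D(F^K_t)^\eta\big]\le CK(1+D_0e^{-ct}).$$

*Proof.* Let $j(w)=(1+w)^{-p}-1+pw\ge0$. Direct computation gives
$$\chi\,\partial_iS_p=p(w_i^p-w_iS_p),\qquad \Delta_iS_p=-pw_iS_p+S_p\,j(w_i)+w_i^p(1+w_i)^{-p},$$
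$$\sum_i\partial_i^2S_p=\lambda^2p\big[(p-1)S_p-2pS_{p+1}+(p+1)S_2S_p\big].$$

Under the probability vector $(w_i)$, increasing functions of $w_i$ are positively correlated. Since $j(w)/w$ is increasing, this gives
$$S_2S_p\le S_{p+1},\qquad S_p\sum_ij(w_i)\le\sum_iw_i^{p-1}j(w_i).$$
Therefore
$$\sum_i\partial_i^2S_p\le\lambda^2p(p-1)\sum_iw_i^p(1-w_i)\le\lambda^2p(p-1)\sum_i\frac{w_i^p}{1+w_i},$$
$$\sum_i\Delta_iS_p\le\sum_iw_i^{p-1}\big[(1+w_i)^{1-p}-1\big]\le-(p-1)\sum_i\frac{w_i^p}{1+w_i}.$$
The last step uses $p\le2$. Also $\chi\partial_iS_p\le\Delta_iS_p+pw_i^p$ and $\sum_{i>K}w_i^p\le K^{1-p}$. Hence
$$\mathcal LS_p\le-c_pS_p+pK^{1-p},\qquad c_p=\tfrac12(p-1)(1-p\lambda^2)>0. \tag{6}$$
This gives the first bound.

For the second, note that
$$\mathcal L\log Z_1=\lambda^2(1-S_2)+\sum_{i>K}w_i+\sum_{i\le K}\log(1+w_i)\ge1+\lambda^2-\tfrac32S_2,$$
$$\mathcal L\log Z_{1/2}\le\frac{\mathcal LZ_{1/2}}{Z_{1/2}}\le\frac{\lambda^2}4+\frac12+\frac12\min\Big(1,\frac{\sqrt K}{S_{1/2}}\Big).$$
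Put $G=\log S_{1/2}+S_p/c_p$. Use $\log S_{1/2}=\log Z_{1/2}-\frac12\log Z_1$, the bound $S_2\le S_p$, and (6). We get
$$\mathcal LG\le-\frac{\lambda^2}4+\frac12\min\Big(1,\frac{\sqrt K}{S_{1/2}}\Big)+CK^{1-p}.$$
For large $K$ this is always at most 1. It is at most $-\lambda^2/8$ once $S_{1/2}\ge C\sqrt K$.

The formulas above also show that $\sum_i(|\partial_iG|+|\Delta_iG|)\le C$. So, for a small fixed $\eta$,
$$\mathcal Le^{\eta G}\le e^{\eta G}(\eta\,\mathcal LG+C\eta^2)\le-c\,e^{\eta G}+C\sqrt K .$$
The second bound follows, because $e^{\eta G}\asymp S_{1/2}^\eta$, $1\le S_{1/2}(0)\le C\sqrt KD_0$, and $D(F^K)\le C(S_{1/2}+K)$. ∎

**Lemma 8.** For $t\le1$, $\ \mathbb E\|\hat F_t^K-\mathsf T_t\hat F_0^K\|_\lambda\le CS_p(0)^{1/p}$.

*Proof.* Translate so that $F_0^K=\hat F_0^K$, and write $Z_p=Z_p(0)$. Use Section 3 with the weight $e^{p\lambda x}$. By (5), $\mathbb E\int M_t^2e^{p\lambda x}dx\le CZ_p/K^2$. By (4) and the moment bound on $R$, $\mathbb E\|M_t\|_{p\lambda}\le CZ_p/K$.

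Split the line at the point $z$ with $e^{p\lambda z}=Z_p$, and use Cauchy–Schwarz on $(-\infty,z)$. Then
$$\mathbb E\|M_t\|_\lambda\le\frac CK\Big(Z_p^{1/2}e^{(2-p)\lambda z/2}+Z_p\,e^{-(p-1)\lambda z}\Big)\le\frac{CZ_p^{1/p}}K\le CS_p(0)^{1/p}.$$
Let $G=F_t^K(\cdot+\sigma^*t)$. By (3) and Gronwall's lemma, the same bound holds for $\mathbb E\|G-\mathsf T_tF_0^K\|_\lambda$. Translates of a monotone function are ordered, so
$$\|\hat G-G\|_\lambda=\big|c_*-\|G\|_\lambda\big|\le\|G-\mathsf T_tF_0^K\|_\lambda .$$
Since $\hat G=\hat F^K_t$, the lemma follows. ∎

*Proof of Theorem 2.* All the distances are at most $2c_*$, so we may assume that $K$ is large. Telescope over unit time steps, using nonexpansiveness, the Markov property, and Lemmas 7 and 8. For $s\le t$ this gives
$$\mathbb E\|\hat F_t^K-\mathsf T_{t-s}\hat F_s^K\|_\lambda\le CK^{-\gamma}(1+t-s+D_0e^{-cs}). \tag{7}$$

Let $u=2\log K/(\eta\kappa)$. By Lemma 6,
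$$\|\mathsf T_u\hat F_s^K-F^*\|_\lambda\le\min\big(2c_*,\,Ce^{-\kappa u}D(F_s^K)\big)\le CK^{-2}D(F_s^K)^\eta .$$
Take $s=t-u$, and use Lemma 7 and (7). For $t\ge u$ we obtain
$$\mathbb E\|\hat F_t^K-F^*\|_\lambda\le CK^{-\gamma}\big(\log K+D_0e^{-c(t-u)}\big). \tag{8}$$
This proves the second assertion.

For the first, note that $\hat F_t=\mathsf T_t\hat F_0$. By nonexpansiveness we may assume $F_0=F_0^K$. For $t\le u$, use (7) with $s=0$. For $t\ge u$, use (8) and Lemma 6. ∎

## 5. An exact formula for the speed

Let $g$ be Lipschitz and piecewise $C^1$ on $(0,1)$, with $g(u)\asymp u(1-u)$. Let $\omega:\mathbb R\to(0,1)$ solve $\omega'=g(\omega)$. Take independent uniform variables $U_i$ on $(0,1)$, with law $\mathbf P$, and put $\zeta_i=-\omega^{-1}(U_i)$. For a configuration $x$, define
$$\Psi(x)=\mathbf E\max_i(x_i+\zeta_i).$$
Let $I$ be the rank that attains the maximum, and let $U=U_I$.

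The next identity is a particle version of the Hadeler–Rothe formula [22] for wave speeds. The functional $\Psi$ is an integrated form of McKean's product functional [23].

**Proposition 9.** For every configuration,
$$\mathcal L\Psi(x)=\mathbf E\Big[g'(U)+\frac{U(1-U)}{g(U)}1_{I\le K}+\chi1_{I>K}\Big]. \tag{9}$$
Starting from one particle,
$$\sigma_K=\lim_{n\to\infty}\frac1n\int_0^n\mathbb E\,\mathcal L\Psi(X(s))\,ds. \tag{10}$$
Moreover,
$$\mathbf P(I\le K,\ U\le\varepsilon)\le K\varepsilon,\qquad\text{and}\qquad U\le\min_{j\le K}U_j\ \text{ on }\{I>K\}. \tag{11}$$

*Proof.* Write $\omega_i=\omega(x_i-z)$ and $\Pi_i=\prod_{j\ne i}(1-\omega_j)$. Then
$$\Psi=\int\Big[1-\prod_j(1-\omega_j)-1_{z<0}\Big]dz,\qquad\mathbf P(I=i,\ x_i+\zeta_i\in dz)=\Pi_i\,g(\omega_i)\,dz. \tag{12}$$
On the latter event $U=\omega_i$. Since $\omega''=g'(\omega)g(\omega)$ is integrable, $\Psi$ is $C^2$, and
$$\partial_i\Psi=\int\Pi_i\,g(\omega_i)\,dz,\qquad\partial_i^2\Psi=\int\Pi_i\,g'(\omega_i)g(\omega_i)\,dz,$$
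$$\Delta_i\Psi=\int\Pi_i\,\omega_i(1-\omega_i)\,dz .$$
Summing gives (9).

The quantities $\sum_i|\partial_i\Psi|$, $\sum_i|\Delta_i\Psi|$ and $\mathcal L\Psi$ are bounded, so Dynkin's formula applies. The $\zeta_i$ have exponential tails, so $|\Psi(x)-x_1|\le C_g(1+\log n)$ for a configuration of $n$ particles. Since $\mathbb En_t\le1+Kt$, Lemma 5 gives (10).

The first part of (11) is a union bound. For the second, if $j\le K<I$ then $x_j\ge x_I$. Hence $\zeta_I\ge\zeta_j$, that is, $U\le U_j$. ∎

In particular, $\inf_x\mathcal L\Psi\le\sigma_K\le\sup_x\mathcal L\Psi$ for every admissible $g$.

## 6. The speed for $\chi>1$

Since $\sigma^*>2$, the classical KPP theory [24] gives a solution of
$$\omega''-\sigma^*\omega'+\omega(1-\omega)=0$$
that increases from 0 to 1. After a translation, $\omega(x)\sim e^{\lambda x}$ and $\omega'/\omega\to\lambda$ at $-\infty$. The ratio $\omega'/(1-\omega)$ has a positive limit at $+\infty$.

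Write $\omega'=g(\omega)$, so that $g'+u(1-u)/g=\sigma^*$. Then (9) becomes
$$\sigma^*-\mathcal L\Psi(x)=\mathcal R(x):=\mathbf E[r(U);\,I>K],\qquad r(u)=\frac{u(1-u)}{g(u)}-\chi .$$
The function $r$ is bounded.

**The behaviour of $r$ at 0.** Put $y=g(u)/u$ and $\tau=\log(1/u)$. Then $dy/d\tau=y+(1-u)/y-\sigma^*$, which is negative when $y=\lambda$. Since $y\to0$ as $\tau\to0$, the difference $\epsilon=\lambda-y$ stays positive. It satisfies
$$\frac{d\epsilon}{d\tau}=-\Big(\alpha-1+\frac{\alpha\epsilon}y\Big)\epsilon+\frac{e^{-\tau}}y,\qquad \frac1y\to\chi\quad(\tau\to\infty).$$
Thus $\epsilon$ decays exponentially, and $\alpha\epsilon/y$ is integrable at infinity. Variation of constants gives the asymptotics of $\epsilon$. The identity $r=(\chi\epsilon-u)/y$ then gives those of $r$:

| | $\epsilon\sim$ | $r(u)\sim$ |
|---|---|---|
| $\alpha<2$ | $b_\chi u^{\alpha-1}$ | $\alpha b_\chi u^{\alpha-1}$ |
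| $\alpha=2$ | $\chi u\log(1/u)$ | $2\sqrt2\,u\log(1/u)$ |
| $\alpha>2$ | $\chi u/(\alpha-2)$ | $2\chi u/(\alpha-2)$ |

For $\alpha<2$ this defines
$$b_\chi=\lim_{u\to0}\frac{\lambda u-g(u)}{u^\alpha}.$$
It is positive because both $\epsilon$ and the forcing term are positive.

Let $\beta=\min(\alpha,2)$. The table shows that $r(z/K)/r(1/K)\to z^{\beta-1}$ uniformly for bounded $z>0$. It also shows that $|r(z/K)|\le C(1+z)\,r(1/K)$ for $0<z<K$ and large $K$. By (11),
$$\frac{|r(U)|}{r(1/K)}1_{I>K}\le C\Big(1+K\min_{j\le K}U_j\Big). \tag{13}$$
The right side is bounded in $L^2(\mathbf P)$. In particular $|\mathcal R|\le Cr(1/K)$ for all configurations.

**Lemma 10.** If configurations $x^K$ satisfy $\|\hat F^K-F^*\|_\lambda\to0$, then
$$\frac{\mathcal R(x^K)}{r(1/K)}\to\Gamma(\beta)\,\frac\alpha\beta\,c_*^{-\beta}.$$

*Proof.* Translate so that $F^K=\hat F^K$. Then $c_*w_1=\|F^K\wedge K^{-1}\|_\lambda\to0$, so all the weights are uniformly small.

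Let $\mathcal E=Z_1\exp(-\lambda\max_i(x_i+\zeta_i))$, and substitute $s=Z_1e^{-\lambda z}$ in (12). Uniformly in $i$, and for $s$ in compact subsets of $(0,\infty)$,
$$\omega_i\sim sw_i,\qquad g(\omega_i)\sim\lambda sw_i,\qquad\Pi_i\to e^{-s}.$$
Thus $\mathbf P(I=i,\ \mathcal E\in ds)=(1+o(1))\,w_ie^{-s}ds$, and on this event $U\sim sw_i$. Summing over $i$ shows that $\mathcal E$ converges in law to a standard exponential variable.

By (13) and Cauchy–Schwarz, values of $\mathcal E$ outside a large compact set contribute arbitrarily little to $\mathcal R/r(1/K)$. Since $Kw_i\le1$ for $i>K$, we get
$$\frac{\mathcal R(x^K)}{r(1/K)}=\Gamma(\beta)\sum_{i>K}w_i(Kw_i)^{\beta-1}+o(1)=\Gamma(\beta)\,c_*^{-\beta}\,\|A(F^K)\|_{\beta\lambda}+o(1).$$
Both $A(F^K)$ and $A(F^*)$ vanish on $x\ge\chi\log c_*$. Hence $\|A(F^K)-A(F^*)\|_{\beta\lambda}\le C\|F^K-F^*\|_\lambda\to0$. Finally, $\|A(F^*)\|_{\beta\lambda}=\alpha/\beta$. ∎

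Lemma 10 holds along every such sequence. So, for large $K$, the ratio $\mathcal R/r(1/K)$ is uniformly close to its limit on a small enough neighbourhood of $F^*$. Elsewhere the ratio is bounded. By Theorem 2, the probability that $\hat F^K_t$ lies outside this neighbourhood vanishes as $t\to\infty$ and then $K\to\infty$. Now (10) gives
$$\sigma^*-\sigma_K\sim\Gamma(\beta)\,\frac\alpha\beta\,c_*^{-\beta}\,r(1/K).$$
Inserting the table proves the last three cases of Theorem 3.

## 7. Test functions for $\chi\le1$

Let $\mu>0$ be small and $v=2\sqrt{1-\mu^2}=2-\mu^2+O(\mu^4)$. Now put $\tau=\log\frac{1-u}u$, and take $g(u)=u(1-u)y(\tau)$. The integrand in (9) equals
$$\Lambda_{\rm grow}=(1-2u)y-\dot y+1/y\quad\text{on }\{I\le K\},$$
$$\Lambda_{\rm go}=(1-2u)y-\dot y+\chi\quad\text{on }\{I>K\}.$$

Given $\tau_0$ and $y_0\in\{\frac13,\frac12\}$, we choose $y$ in three pieces:

- $y=y_0$ for $\tau\le\tau_0$;
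- $\dot y=y+1/y-v>0$ from $\tau_0$ until $y$ reaches $v-\chi$, at $\tau=\tau_1$;
- $y=v-\chi$ for $\tau\ge\tau_1$.

This $g$ is admissible. Since $\chi y\le\chi(2-\chi)\le1$, we have $\Lambda_{\rm go}\le\Lambda_{\rm grow}$ everywhere. Integrating the differential equation gives
$$\tau_1-\tau_0=\Big[\tfrac12\log\big((y-\tfrac v2)^2+\mu^2\big)+\frac v{2\mu}\arctan\frac{y-v/2}\mu\Big]_{y_0}^{v-\chi}.$$
Therefore
$$\tau_1-\tau_0=\begin{cases}\pi/\mu+O(1),&\chi<1,\\ \pi/(2\mu)+\log\mu+O(1),&\chi=1.\end{cases} \tag{14}$$

**Upper bounds on $\sigma_K$.** Take $y_0=\frac12$ and $\tau_0=-\log3$. For $\tau<\tau_0$ we have $u>\frac34$, so $\Lambda_{\rm grow}\le\frac74\le v$. On $(\tau_0,\tau_1)$ we have $\Lambda_{\rm grow}=v-2uy\le v$. For $\tau>\tau_1$ we have $\Lambda_{\rm go}\le v$ and $u<e^{-\tau_1}$. So (11) gives
$$\sigma_K\le v+Ke^{-\tau_1}\Big(\frac1{v-\chi}-\chi\Big).$$

If $\chi<1$, take $\pi/\mu=\log K+3\log\log K$. If $\chi=1$, the bracket is $O(\mu^2)$, and we take $\pi/(2\mu)=\log K+2\log\log K$. In both cases (14) gives
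$$\sigma_K\le2-\mu^2+O(\log^{-3}K).$$
These are the upper bounds on $\sigma_K$ required in Theorem 3.

**Lower bound for $\chi=1$.** Take $y_0=\frac13$, $\tau_0=3\log\log K$ and $\pi/(2\mu)=\log K-3\log\log K$. By (14), $u_1:=(1+e^{\tau_1})^{-1}\asymp(\log K)/K$.

For $\tau<\tau_0$ we have $\Lambda_{\rm grow}\ge\frac83$. For $\tau>\tau_0$ we have $\Lambda_{\rm grow}\ge v-2e^{-\tau_0}$. The same bound holds for $\Lambda_{\rm go}$ when $\tau>\tau_1$. Everywhere, $\Lambda_{\rm grow}-\Lambda_{\rm go}\le2$. By (11), $\mathbf P(I>K,\ U>u_1)\le(1-u_1)^K\le K^{-c}$. Hence
$$\sigma_K\ge v-2e^{-\tau_0}-2K^{-c}=2-\frac{\pi^2}{4\log^2K}-O\Big(\frac{\log\log K}{\log^3K}\Big).$$
This completes the case $\chi=1$.

## 8. The second-order lower bound for $\chi<1$

We compare with a branching Brownian motion killed outside a strip, a strategy used in [5, 9, 10]. Set
$$L=\lfloor\log K+3\log\log K-2\log\log\log K\rfloor,\qquad T=L^3,\qquad\theta=L^3e^{-L},$$
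and define $v>0$ by $v^2/4=1-\pi^2/L^2-1/T$. For large $K$ we have $\theta K\ge c\log^2L$. It suffices to prove
$$\sigma_K\ge v-O(L^{-3}). \tag{15}$$

Let $Y$ be a branching Brownian motion with motion generator $\partial_x^2-v\partial_x$ and branching rate 1, killed on leaving $(0,L)$. Let $\nu_s$ be its number of particles. Its mean semigroup is
$$Q_sf(x)=e^{(1-v^2/4)s}\int_0^Le^{v(x-y)/2}q_s(x,y)f(y)\,dy,$$
where $q$ is the Dirichlet heat kernel of $(0,L)$. Put
$$\varsigma(x)=\sin(\pi x/L),\qquad\phi(x)=Le^{v(x-L)/2}\varsigma(x),\qquad\Phi_s=\sum_i\phi(Y_i(s)).$$
Then $Q_s\phi=e^{s/T}\phi$ and $\phi(L-z)\le\pi ze^{-z/2}\le C$. Also $\phi(L-1)\to\pi/e\in(1,2)$.

**Lemma 11.** Let $\delta=e^{-L/5}$. For large $L$ and $s\le2T$,
$$\psi_s:=\int_0^sQ_r(\phi^2)\,dr\le C\phi,\qquad\theta\,Q_s1\le C\phi+\delta1_{s<L^2}.$$

*Proof.* The Markov semigroup $\tilde Q_rf=e^{-r/T}Q_r(\phi f)/\phi$ is that of Brownian motion conditioned to stay in $(0,L)$. Its generator is $f\mapsto\varsigma^{-2}(\varsigma^2f')'$. Let $\bar\phi=\int\phi\varsigma^2/\int\varsigma^2=O(L^{-3})$, and define $G$ by
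$$G'(x)=\varsigma(x)^{-2}\int_0^x\varsigma^2(\bar\phi-\phi)=-\varsigma(x)^{-2}\int_x^L\varsigma^2(\bar\phi-\phi).$$
The first expression gives $|G'|\le CL^{-2}$ on $(0,L/2]$. The second gives $|G'(L-z)|\le C(L^{-2}+(1+z)^{-2})$ for $z\le L/2$. So the oscillation of $G$ is at most $C$, and
$$\int_0^s\tilde Q_r\phi\,dr=s\bar\phi+G-\tilde Q_sG\le C .$$
This proves the first bound.

For the second, we use
$$q_s(x,y)\le CL^{-1}e^{-\pi^2s/L^2}\varsigma(x)\varsigma(y)\qquad\text{if }s\ge L^2\text{ or }x-y\ge3L/4 .$$
For $s\ge L^2$ this follows from the sine expansion of $q$. In the other case, scale to $L=1$. The method of images shows that $\partial_x\partial_yq_s$ is bounded on $\{s\le1,\ x\ge\frac34,\ y\le\frac14\}$, and $q_s$ vanishes at $x=1$ and at $y=0$.

These values of $(s,x,y)$ contribute at most $CL^{-2}e^{vx/2}\varsigma(x)\le C\phi(x)/\theta$ to $Q_s1(x)$. The remaining values contribute at most $Ce^{3L/4}\le\delta/\theta$. ∎

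**Lemma 12.** There is a constant $\eta>0$ such that, for large $L$, all $x\in(0,L)$ and all $s\le2T$,
$$\mathbb E_xe^{-\eta\Phi_T}\le e^{-2\eta\phi(x)},\qquad\mathbb E_x(1+\eta\theta)^{\nu_s}\le1+\phi(x)+3\delta1_{s<L^2}.$$

*Proof.* We have $\mathbb E_x\Phi_T=e\,\phi(x)$. By Lemma 11,
$$\mathbb E_x\Phi_T^2=Q_T(\phi^2)(x)+2\int_0^TQ_{T-r}\big[(Q_r\phi)^2\big](x)\,dr\le C\phi(x).$$
The inequality $e^{-z}\le1-z+z^2/2$ gives the first bound for small $\eta$.

For the second, let $h_s^{(k)}(x)=\mathbb E_x\binom{\nu_s}k$. Then $h_s^{(1)}=Q_s1$. For $k\ge2$, splitting a set of $k$ particles at its last common ancestor gives
$$h_s^{(k)}=\int_0^sQ_{s-r}\sum_{j=1}^{k-1}h_r^{(j)}h_r^{(k-j)}\,dr .$$
Put $f_s=\eta\theta Q_s1$. By induction on partial sums, $\sum_{k\ge1}(\eta\theta)^kh^{(k)}_s$ is at most any nonnegative $\bar h_s$ satisfying
$$\bar h_s\ge f_s+\int_0^sQ_{s-r}(\bar h_r^2)\,dr .$$

Take
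$$\bar h_s=(1+s/T)f_s+\eta\psi_s=f_s+\int_0^sQ_{s-r}\big(f_r/T+\eta\phi^2\big)dr .$$
Lemma 11 gives $f_s\le C\eta\phi+\delta$, and hence $f_s^2\le2\delta f_s+C\eta^2\phi^2$. For small $\eta$ and large $L$, it follows that
$$\bar h_s^2\le36\delta f_s+C\eta^2\phi^2\le f_s/T+\eta\phi^2 .$$
So $\bar h$ has the required property. Finally $\bar h_s\le C\eta\phi+3\delta1_{s<L^2}$, which gives the second bound for small $\eta$. ∎

**A subpopulation that survives and stays below $K$.** Let $n_*=\lceil10\eta^{-1}\log L\rceil$. Start $Y$ with $n_*$ particles at $L-1$, so that $\Phi_0\in[n_*,2n_*]$. At each multiple of $T$, stop if $\Phi<n_*$. Otherwise delete leftmost particles one at a time until $\Phi\le2n_*$. Since $\phi\le C\le n_*$, this leaves $\Phi\ge n_*$.

There are three ways to fail before time $L^4$.

1. *The process is stopped.* By Lemma 12 and Markov's inequality, this has probability at most $e^{-\eta n_*}\le L^{-10}$ at each of the $L$ multiples of $T$.

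2. *We have $\nu_t>K/4$ at an integer time $t$.* If $t\in[(k+1)T,(k+2)T]$ with $k\ge0$, bound $\nu_t$ by the number of descendants of the population at time $kT$, ignoring later deletions at multiples of $T$. If $t\le T$, use the initial population. In both cases Lemma 12 bounds the probability by $e^{2n_*}(1+\eta\theta)^{-K/4}\le e^{-c\log^2L}$.

3. *The population grows from at most $K/4$ to more than $K$ in unit time.* Since $e<4$, Chebyshev's inequality for a Yule process bounds this probability by $C/K$.

So, with probability at least $1-2L^{-9}$, the process $Y$ survives until time $L^4$ and never has more than $K$ particles.

**Conclusion.** Start $X$ from one particle at 0. By (2) and the Poisson tail of $N_1$, with probability at least $1-e^{-cL}$ it has at least $n_*$ particles at time $L$, all above $-3L$. From that time on, apply Lemma 4 to the process $Y(t)+vt-4L$. This gives
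$$\mathbb P\big(m_{0,L+L^4}\ge vL^4-4L\big)\ge1-3L^{-9}.$$
On the exceptional event, use $m_{0,t}\ge\sqrt2\,W_1(t)$ and Cauchy–Schwarz. We obtain $\mathbb Em_{0,L+L^4}\ge vL^4-CL$. Lemma 5 now gives (15), which completes the proof of Theorem 3. ∎

**Remark.** Consider $N$-particle branching Brownian motion with $N=K$, in which the particle of rank $K+1$ is deleted as soon as it appears. By Lemma 4 it is dominated by $X$. Sections 2 and 8 apply to it unchanged for its leading particle. Its speed, with generator $\partial_x^2$, therefore has the same second-order expansion as $\sigma_K$ for $\chi<1$. This is the expansion predicted in [8].
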